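\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\setlist[enumerate]{label=(\roman*),leftmargin=*}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\res}{res}
\newcommand{\Hi}{\mathcal H}
\newcommand{\Ki}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\Gd}{\mathcal G}
\newcommand{\Ca}{\mathsf C}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf 1}

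\title{Boundary representations of hyperbolic groups\\ and the duplicity conjecture on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and main results}

By Glimm's theorem, the unitary dual of a locally compact group admits a reasonable classification exactly when the group is of Type I. For groups acting on trees the dividing line is now known. Let $T$ be a locally finite tree and let $G\leq\Aut(T)$ be a closed non-amenable subgroup acting minimally. If $G$ is of Type I, then it is $2$-transitive on $\partial T$ \cite{HR19,CKM23}. The converse was conjectured by Nebbia \cite{Neb99}. It was proved for Radu groups by Semal \cite{Sem23} and in general by Houdayer and Morando \cite{HM26}.

This leaves out all the other groups acting on trees, starting with the free groups. Their irreducible representations cannot be listed, but one may ask whether the boundary still organises them as it does for $\mathrm{SL}_2(\mathbb R)$. For that group, every irreducible tempered representation outside the discrete series occurs in a principal series, a principal series has at most two irreducible summands, and the only coincidences come from a Weyl group of order two. We prove that this picture holds for every unimodular hyperbolic group, whether or not it is of Type I.

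Throughout the paper, $G$ is a second-countable, non-compact, unimodular locally compact group acting continuously, properly and cocompactly by isometries on a proper geodesic hyperbolic space $X$. This covers the infinite word hyperbolic groups, the non-compact unimodular cocompact closed subgroups of $\Aut(T)$ and the adjoint simple Lie groups of real rank one. Representations are unitary and Hilbert spaces are separable. A representation is \textbf{tempered} if it is weakly contained in the regular representation $\lambda$, and \textbf{singular} if it is tempered and disjoint from $\lambda$. An irreducible tempered representation is singular unless it is square-integrable, which never happens when $G$ is discrete.

\begin{definition}
A \textbf{boundary representation} is a pair $(\pi,\mu)$, where $\pi$ is a representation of $G$ and $\mu$ is a unital $*$-representation of $C(\partial X)$ on the same space, such that $\pi(g)\mu(f)\pi(g)^{-1}=\mu(f\circ g^{-1})$. It is \textbf{irreducible} if no proper non-zero closed subspace is invariant under both $\pi$ and $\mu$.

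A \textbf{realisation} of a representation $\pi$ is a boundary representation $(\pi',\mu)$ together with an isometric intertwiner $\iota$ from $\pi$ to $\pi'$ whose image is cyclic for $\mu$. It is \textbf{perfect} if $\iota$ is onto. Realisations are counted up to unitaries compatible with $\pi'$, $\mu$ and $\iota$.
\end{definition}

A representation has a realisation if and only if it is tempered. When $G$ is transitive on $\partial X$, the boundary representations are those induced from the stabiliser of a boundary point. In general they replace parabolic induction.

\begin{definition}
An irreducible tempered representation $\pi$ satisfies:
\begin{enumerate}
\item \textbf{monotony} if it has exactly one realisation, and this one is perfect;
\item \textbf{duplicity} if it has exactly two perfect realisations $(\pi,\mu_1)$ and $(\pi,\mu_2)$, and every other realisation is the map $v\mapsto(\sqrt\theta\, v,\sqrt{1-\theta}\,v)$ into their direct sum for some $0<\theta<1$;
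\item \textbf{oddity} if it has exactly one realisation, this one is an irreducible boundary representation, and $\pi'\simeq\pi\oplus\pi^\flat$ with $\pi^\flat$ irreducible and not equivalent to $\pi$.
\end{enumerate}
\end{definition}

The following conjecture is due to Kuhn and Steger, see \cite{KS01,HKS22}.

\begin{conjecture*}[Duplicity conjecture]
Every irreducible tempered representation of a finitely generated non-abelian free group satisfies monotony, duplicity or oddity.
\end{conjecture*}

Kuhn and Steger proved that monotony holds unless $\pi$ has a non-zero vector all of whose matrix coefficients have bounded $\ell^2$-norms on spheres \cite{KS01}. The three alternatives have been studied for representations built from finite systems of matrices \cite{KSS16}. Hebisch, Kuhn and Steger established duplicity and oddity in the presence of realisations satisfying a finite trace condition \cite{HKS22}. For hyperbolic groups, Boyer and Garncarek proved monotony of the representations attached to Patterson--Sullivan measures \cite{BG19}. To our knowledge the conjecture has remained open. Our first result proves it, for all the groups considered here.

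\begin{theoremletter}\label{thmA}
Every irreducible singular representation of $G$ satisfies monotony, duplicity or oddity. In particular, the duplicity conjecture is true.
\end{theoremletter}

Our second result starts from the boundary.

\begin{theoremletter}\label{thmB}
Let $(\pi,\mu)$ be an irreducible boundary representation of $G$. Then exactly one of the following holds:
\begin{enumerate}
\item $\pi$ is contained in a multiple of $\lambda$;
\item $\pi$ is singular and irreducible;
\item $\pi$ is the direct sum of two inequivalent singular irreducible representations.
\end{enumerate}
\end{theoremletter}

Thus the singular irreducible boundary representations and the singular irreducible representations of $G$ correspond to each other one to one, two to one or one to two, as for $\mathrm{SL}_2(\mathbb R)$. An ergodic quasi-invariant measure $\nu$ gives an irreducible boundary representation on $L^2(\partial X,\nu)$, with $\mu$ acting by multiplication. This yields the following.

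\begin{corollary*}
For every ergodic quasi-invariant measure $\nu$ on $\partial X$, the Koopman representation on $L^2(\partial X,\nu)$ is contained in a multiple of $\lambda$, or is irreducible, or is the sum of two inequivalent irreducible representations.
\end{corollary*}

Irreducibility theorems such as those of \cite{FTS94,BM11,Gar14} rest on precise estimates for a particular measure. The corollary needs no estimate, but it does not say which alternative occurs.

Both theorems come from a weak type inequality that has independent interest. Fix $o\in X$. A continuous function $f$ on $\overline X=X\cup\partial X$ is \textbf{H\"older} if $|f(x)-f(y)|\leq Ce^{-\alpha(x|y)_o}$ for some $C,\alpha>0$, where $(x|y)_o$ is the Gromov product. We denote by $\tau$ the Plancherel trace of $\lambda(G)''$.

\begin{theoremletter}\label{thmC}
Suppose that $G$ is discrete and let $f$ be a H\"older function. Then the Fourier multiplier $T_f:\lambda(g)\mapsto f(go)\lambda(g)$ is of weak type $(1,1)$. That is, there is a constant $C$ such that
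\[
\tau\big(\one_{(s,\infty)}(|T_fx|)\big)\leq Cs^{-1}\tau(|x|)\qquad\forall s>0,\ \forall x\in\lambda(\mathbb C[G]).
\]
\end{theoremletter}

When $G$ is free and $f$ depends only on the first letter, $T_f$ is a free Hilbert transform. Mei and Ricard proved that these are bounded on $L^p$ for $1<p<\infty$ \cite{MR17}. Theorem \ref{thmC} gives the endpoint estimate.

The proofs are modelled on the Cauchy transform of a measure on the circle, which is the case $G=\mathbb Z$. The classical results behind them are Kolmogorov's weak type inequality, Aleksandrov's theorem on the $A$-integral, and the theorem of Hru\v s\v cev and Vinogradov that the large values of a Cauchy transform detect the singular part of the measure, see \cite{CMR06}. The resolvent in Section \ref{sec:cauchy} was suggested by the normalised Cauchy transform and by the Kaczmarz algorithm \cite{KM01}. The cancellation used to estimate it is a relative of the Cotlar identity of \cite{MR17}.

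\subsection*{Structure of the paper}
Section \ref{sec:prelim} contains a form of Haagerup's inequality and defines the residue of a function on $G$. In Section \ref{sec:cauchy} we attach a Cauchy transform to each boundary representation, prove a weak type inequality and a uniqueness theorem for it, and deduce Theorem \ref{thmC}. In Section \ref{sec:pairing} we show that residues satisfy a reciprocity law and detect imperfect realisations. Theorems \ref{thmA} and \ref{thmB} are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

Inner products are linear in the first variable. We write $|g|=d(o,go)$, $S_n=\{g\in G:n\leq|g|<n+1\}$ and $c^*(g)=\overline{c(g^{-1})}$. The symbol $\lesssim$ denotes an inequality up to a constant depending only on $G$, $X$, $o$ and the H\"older functions at hand. An \textbf{invariant subspace} is a closed $G$-invariant subspace.

We extend the Gromov product to $\overline X$ by lower limits and use the following standard facts \cite{CDP90}. For $x,y\in X$ and $\omega\in\overline X$ we have
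\begin{equation}\label{eq:gromov}
0\leq(y|\omega)_x\leq d(x,y),\qquad (y|\omega)_x+(x|\omega)_y=d(x,y)+O(1),
\end{equation}
and geodesics from $x$ to $y$ and from $x$ to $\omega$ stay uniformly close until time $(y|\omega)_x$. The H\"older functions form a $G$-invariant $*$-algebra $\A$. It contains the Lipschitz functions for a visual metric on $\overline X$, so its restriction to $\partial X$ is dense in $C(\partial X)$.

\subsection{A Haagerup inequality}

The estimates of this subsection are variants of Haagerup's inequality \cite{Haa79}. A \textbf{covariant pair} is defined like a boundary representation, with $\overline X$ in place of $\partial X$. Every boundary representation is one. We extend $\mu$ to bounded Borel functions and write $\mu(D)=\mu(\one_D)$. For $s\in G$ and $i\in\mathbb N$ we set
\[
D_i(s)=\{\omega\in\overline X: i\leq(so|\omega)_o<i+1\}.
\]
If $s\in S_n$, the sets $D_0(s),\dots,D_n(s)$ partition $\overline X$.

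\begin{lemma}\label{lem:count}
Let $(\pi,\mu)$ be a covariant pair, $v,w$ be vectors and $0\leq i\leq n$. Then
\[
\int_{S_n}\|\mu(D_i(s))w\|^2\,\|\mu(D_i(s))\pi(s)v\|^2\,ds\lesssim\|v\|^2\|w\|^2 .
\]
\end{lemma}
\begin{proof}
Apply Fubini's theorem to the measures $\ip{\mu(\cdot)w}{w}$ and $\ip{\mu(\cdot)v}{v}$. It then suffices to bound, uniformly in $\omega,\omega'\in\overline X$, the Haar measure of the set of $s\in S_n$ with $\omega\in D_i(s)$ and $s\omega'\in D_i(s)$.

Let $x$ be the point at time $i$ on a geodesic from $o$ to $\omega$, and let $x'$ be the point at time $n-i$ on a geodesic from $o$ to $\omega'$. We take the endpoint if the geodesic is too short. For $s$ as above, \eqref{eq:gromov} gives $(o|s\omega')_{so}=n-i+O(1)$. Hence both $x$ and $sx'$ are uniformly close to the point at time $i$ on a geodesic from $o$ to $so$. By cocompactness, $x$ and $x'$ are uniformly close to points $go$ and $g'o$. Therefore $g^{-1}sg'$ lies in a fixed compact set, and we conclude by unimodularity.
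\end{proof}

For $h,g\in G$ and $\omega\in\overline X$ we will use the three integers
\begin{equation}\label{eq:nki}
n=\lfloor d(ho,go)\rfloor,\qquad k=\lfloor(go|o)_{ho}\rfloor,\qquad i=\lfloor(go|\omega)_{ho}\rfloor .
\end{equation}
Thus $k$ and $i$ locate the projections of $o$ and $\omega$ on a geodesic from $ho$ to $go$. A kernel $K$ acts on $L^2(G)$ by $(Kb)(g)=\int b(h)K(h,g)\,dh$.

\begin{lemma}\label{lem:kernel}
Let $(\pi,\mu)$ be a covariant pair and let $v,w$ be unit vectors.
\begin{enumerate}
\item Let $\Psi$ be a Borel function on $G\times\overline X$ with $|\Psi(s,\omega)|\leq\theta(n,i)$ for $s\in S_n$ and $\omega\in D_i(s)$. Then $c(s)=\ip{\mu(\Psi(s,\cdot))w}{\pi(s)v}$ satisfies $\|c\one_{S_n}\|_2\lesssim\sum_{i\leq n}\theta(n,i)$.
\item Let $\Psi$ be a Borel function on $G\times G\times\overline X$ with $|\Psi(h,g,\omega)|\leq\theta(n,k,i)$, in the notation \eqref{eq:nki}. Then the kernel
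\[
K(h,g)=\ip{\mu(\Psi(h,g,\cdot))\pi(h)v}{\pi(g)v}
\]
has operator norm $\lesssim\sum_n\sum_{k,i\leq n}\theta(n,k,i)$. We call $\Psi$ the \textbf{symbol} of $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $c_i(s)=\|\mu(D_i(s))w\|\,\|\mu(D_i(s))\pi(s)v\|$. On $S_n$ we have $|c|\leq\sum_i\theta(n,i)c_i$, so (i) follows from Lemma \ref{lem:count}.

For (ii), take $w=v$. If $s\in S_n$ and $h^{-1}o\in D_k(s)$, then $|K(h,hs)|\leq\sum_i\theta(n,k,i)c_i(s)$. The right regular representation $\rho$ and the operators $\nu(f)$ of multiplication by $h\mapsto f(h^{-1}o)$ form a covariant pair on $L^2(G)$. For unit vectors $b,b'\in L^2(G)$ we have
\[
\int_{h^{-1}o\in D_k(s)}|b(h)b'(hs)|\,dh\leq c'_k(s):=\|\nu(D_k(s))b\|\,\|\nu(D_k(s))\rho(s)b'\|.
\]
Hence $\iint|b(h)K(h,g)b'(g)|\,dh\,dg\leq\sum_{n,k,i}\theta(n,k,i)\int_{S_n}c_ic_k'$. The last integrals are uniformly bounded, by the Cauchy--Schwarz inequality and Lemma \ref{lem:count}.
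\end{proof}

Taking $\Psi=1$ in (i), we obtain for every covariant pair, and in particular for $\pi=\lambda$,
\begin{equation}\label{eq:RD}
\|\ip{w}{\pi(\cdot)v}\one_{S_n}\|_2\lesssim(n+1)\|v\|\|w\|,\qquad\|\pi(x)\|\lesssim\sum_n(n+1)\|x\one_{S_n}\|_2 .
\end{equation}
Applying the second inequality to the convolution powers of $x^**x$, with $x\in C_c(G)$, gives $\|\pi(x)\|\leq\|\lambda(x)\|$. So boundary representations are tempered. Conversely, every tempered representation has a realisation, because a representation of $C^*_r(G)$ is contained in the restriction of a representation of the larger algebra $C(\partial X)\rtimes_rG$ \cite[2.10.2]{Dix77}.

The space of a tempered representation splits as $\Hi=\Hi_a\oplus\Hi_s$, where $\Hi_a$ is contained in a multiple of $\lambda$ and $\Hi_s$ is singular. Every invariant subspace splits accordingly.

\begin{lemma}\label{lem:split}
The vectors $w\in\Hi_a$ such that $\ip{w}{\pi(\cdot)v}\in L^2(G)$ for all $v\in\Hi$ are dense in $\Hi_a$. For each $w\in\Hi_s$ there are $x_m\in C_c(G)$ with $\pi(x_m)w\to w$ and $\|x_m\|_2\to0$.
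\end{lemma}
\begin{proof}
For the first assertion, embed $\Hi_a$ in a multiple of $L^2(G)$ and project finite tuples of elements of $C_c(G)$ onto it. For the second, choose $a\in C_c(G)$ with $\pi(a)w$ close to $w$. By disjointness, the von Neumann algebra generated by $G$ on $\Hi_s\oplus L^2(G)$ contains $1\oplus0$. Hence there is $a'\in C_c(G)$ such that $(\pi(a'*a)w,\,a'*a)$ is close to $(\pi(a)w,0)$.
\end{proof}

\subsection{Residues}

Let $M=\lambda(G)''$. We identify $L^2(G)$ with the space $L^2(M,\tau)$ of square-integrable operators affiliated with $M$, see \cite{Tak03}. Then $c\mapsto c^*$ is the adjoint, and convolution is the operator product as soon as one factor is a bounded operator. The \textbf{rank} of an operator is the trace of its left support, or equivalently of its right support. For $x\in L^2(M,\tau)$ and $t>0$, let $k_t(x)$ be the $L^2$-distance from $x$ to the elements of rank at most $t$. Equivalently,
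\[
k_t(x)=\inf\{\|x(1-p)\|_2: p\in M\text{ a projection},\ \tau(p)\leq t\}.
\]
This quantity is non-increasing in $t$, is $1$-Lipschitz in $x$ and satisfies
\begin{equation}\label{eq:k}
k_{t+t'}(x+x')\leq k_t(x)+k_{t'}(x'),\qquad k_t(x^*)=k_t(x),\qquad k_t(ax)\leq\|a\|k_t(x)
\end{equation}
for $a\in M$. By Chebyshev's inequality, removing a further projection of trace at most $t$ from $x(1-p)$ leaves an operator of norm at most $t^{-1/2}\|x(1-p)\|_2$. Hence, if $a$, $x$ and $ax$ belong to $L^2(M,\tau)$, then
\begin{equation}\label{eq:kprod}
k_{2t}(ax)\leq t^{-1/2}\|a\|_2\,k_t(x).
\end{equation}

Let $\Gd$ be the space of functions $c$ on $G$ with $\sup_n\|c\one_{S_n}\|_2<\infty$. This is the good vector bound of \cite{KS01}. The space $\Gd$ is stable under $c\mapsto c^*$ and under convolution with $C_c(G)$. For $c\in\Gd$ and $0<\eps\leq1$ we set $c_\eps(g)=e^{-\eps|g|}c(g)$, so that $\|c_\eps\|_2=O(\eps^{-1/2})$.

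\begin{definition}
For $c\in\Gd$ we set $\kappa_t(c)=\limsup_{\eps\to0}k_t(c_\eps)$. The \textbf{residue} of $c$ is
\[
\res(c)=\limsup_{t\to0}\sqrt t\,\kappa_t(c)\in[0,\infty].
\]
\end{definition}

For $G=\mathbb Z$, the function $\one_{\mathbb N}$ has a positive residue, coming from the pole of $1/(1-z)$. The constant function $1$ has residue zero, because the Poisson kernel concentrates on small sets.

\begin{lemma}\label{lem:res}
Let $c,c'\in\Gd$ and $x\in C_c(G)$.
\begin{enumerate}
\item $\kappa_{t+t'}(c+c')\leq\kappa_t(c)+\kappa_{t'}(c')$ and $\res(c^*)=\res(c)$.
\item $\res(c+c')\leq\sqrt2(\res(c)+\res(c'))$. If $\res(c')=0$, for instance if $c'\in L^2(G)$, then $\res(c+c')=\res(c)$.
\item $\kappa_t(x*c)\leq\|\lambda(x)\|\kappa_t(c)$ and $\kappa_{2t}(x*c)\leq t^{-1/2}\|x\|_2\,\kappa_t(c)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assertion (i) follows from \eqref{eq:k}. It gives $\res(c+c')\leq(1-\theta)^{-1/2}\res(c)+\theta^{-1/2}\res(c')$ for $0<\theta<1$, and hence (ii). Since $x$ has compact support, $|(x*c)_\eps-x*c_\eps|\leq C\eps\,|x|*|c_\eps|$ for a constant $C$. The right-hand side tends to $0$ in $L^2(G)$. So (iii) follows from \eqref{eq:k} and \eqref{eq:kprod}.
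\end{proof}

\section{The Cauchy transform}\label{sec:cauchy}

This section contains the analytic part of the argument. We fix a boundary representation $(\pi,\mu)$ on a space $\Hi$. An element $\xi=\sum f_j\otimes v_j$ of the algebraic tensor product $\A\otimes\Hi$ is viewed as a function $\overline X\to\Hi$, and we set $\mu(\xi)=\sum\mu(f_j)v_j$.

\begin{definition}
The \textbf{Cauchy transform} of $w\in\Hi$ and $\xi\in\A\otimes\Hi$ is the function
\[
\Ca(w,\xi):G\to\mathbb C:g\mapsto\big\langle w,\pi(g)\big(\xi(g^{-1}o)-\mu(\xi)\big)\big\rangle.
\]
\end{definition}

It is linear in $w$ and conjugate linear in $\xi$. It is therefore enough to study $\xi=f\otimes v$, where $v$ is a unit vector and $f$ is real with $|f|\leq1$. We fix such $v$ and $f$, let $\alpha$ be a H\"older exponent of $f$, and set
\[
y^w=\Ca(w,f\otimes v),\qquad\Delta_g(x,x')=f(g^{-1}x)-f(g^{-1}x').
\]
Then $|\Delta_g(x,x')|\lesssim e^{-\alpha(x|x')_{go}}$, and covariance gives
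\[
y^w(g)=\ip{w}{a_g},\qquad\text{where } a_g=\mu(\Delta_g(o,\cdot))\pi(g)v .
\]
For $g\in S_n$ and $\omega\in D_i(g)$ we have $|\Delta_g(o,\omega)|\lesssim e^{-\alpha(n-i)}$ by \eqref{eq:gromov}. Lemma \ref{lem:kernel}(i) thus shows that all Cauchy transforms belong to $\Gd$.

\subsection{A resolvent identity}

Set $f_0=1$, $f_1=f$, $v_0=-\mu(f)v$ and $v_1=v$. Let $R_j$ be the operator of multiplication by $g\mapsto f_j(g^{-1}o)$.

\begin{proposition}\label{prop:resolvent}
There is $\beta_0\in(0,1]$, depending only on $f$, with the following property. For all $0<\beta\leq\beta_0$, $0<\eps\leq1$ and $w\in\Hi$, there is $b\in L^2(G)$ such that:
\begin{enumerate}
\item $\|b\|_2\leq\sqrt\beta\,\|w\|$.
\item $y^w_\eps=\beta^{-1}b+\sum_{j=0}^1(R_jb)*y^{v_j}_\eps$.
\item $R_1y^w_\eps=\beta^{-1}R_1b+\sum_{j=0}^1(R_jb)*(R_1y^{v_j}_\eps)+e$, where $\|e\|_2\lesssim\|b\|_2$.
\item For each $a\in C_c(G)$ we have $|\ip{y^w_\eps-\beta^{-1}b}{a}|\leq C_a\|b\|_2$, where $C_a$ depends only on $a$ and $f$.
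\end{enumerate}
\end{proposition}
\begin{proof}
Consider the following functions of $(h,g,\omega)$:
\[
P=\Delta_h(o,go),\qquad P'=\Delta_h(go,\omega),\qquad Q=\Delta_g(o,ho),\qquad Q'=\Delta_g(ho,\omega).
\]
We have $P+P'=\Delta_h(o,\omega)$ and $Q+Q'=\Delta_g(o,\omega)$. In the notation \eqref{eq:nki}, it follows from \eqref{eq:gromov} that
\begin{equation}\label{eq:PQ}
|P|\lesssim e^{-\alpha k},\qquad|P'|\lesssim e^{-\alpha i},\qquad|Q|\lesssim e^{-\alpha(n-k)},\qquad|Q'|\lesssim e^{-\alpha(n-i)} .
\end{equation}
In particular $PQ$ and $P'Q'$ are $\lesssim e^{-\alpha n}$ in absolute value. By Lemma \ref{lem:kernel}(ii), a kernel whose symbol satisfies such a bound has norm $\lesssim1$.

Let $Z$ be the kernel with symbol $(P+P')Q'$. Since $a_h=\sum_jf_j(h^{-1}o)\pi(h)v_j$, we have
\[
Z(h,g)=\ip{a_h}{\pi(h)a_{h^{-1}g}}=\sum_jf_j(h^{-1}o)\,y^{v_j}(h^{-1}g).
\]
The kernel $Z_\eps(h,g)=e^{-\eps d(ho,go)}Z(h,g)$ defines a bounded operator by Lemma \ref{lem:kernel}(ii), and
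\begin{equation}\label{eq:Z}
Z_\eps b=\sum_j(R_jb)*y^{v_j}_\eps .
\end{equation}

We first bound the real part of $Z_\eps$ from below, uniformly in $\eps$. The adjoint kernel $Z^*(h,g)=\overline{Z(g,h)}$ has symbol $P'(Q+Q')$. The Gram kernel $\Gamma(h,g)=\ip{a_h}{a_g}$ has symbol $(P+P')(Q+Q')$. So the symbol of $\Gamma-Z-Z^*$ is $PQ-P'Q'$, and
\begin{equation}\label{eq:cotlar}
\big\|e^{-\eps d(ho,go)}\Gamma-Z_\eps-Z_\eps^*\big\|\lesssim1 .
\end{equation}
The weight in \eqref{eq:cotlar} need not be a positive definite kernel, so we replace it by $e^{-\eps\left||g|-|h|\right|}$. We have $|g|-|h|=d(ho,go)-2(go|o)_{ho}$. With $m=\min(k,n-k)$, this gives
\[
0\leq e^{-\eps\left||g|-|h|\right|}-e^{-\eps d(ho,go)}\lesssim\eps(1+m)e^{-\eps|n-2k|}.
\]
By \eqref{eq:PQ}, the symbol of $\Gamma$ is $\lesssim e^{-\alpha n}+e^{-\alpha(k+n-i)}+e^{-\alpha(i+n-k)}$ in absolute value. The sum of this bound over $0\leq i\leq n$ is $\lesssim e^{-\alpha m}$. The map $(n,k)\mapsto(m,|n-2k|)$ is at most two to one. By Lemma \ref{lem:kernel}(ii), the change of weight therefore modifies the operator by a term of norm
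\[
\lesssim\sum_{m\geq0}(1+m)e^{-\alpha m}\sum_{l\geq0}\eps e^{-\eps l}\lesssim1 .
\]

The function $e^{-\eps|r|}$ is positive definite on $\mathbb R$. Choose unit vectors $\zeta_r$ in a Hilbert space with $\ip{\zeta_r}{\zeta_{r'}}=e^{-\eps|r-r'|}$, and set $Ub=\int b(g)\,a_g\otimes\zeta_{|g|}\,dg$ for $b\in C_c(G)$. The quadratic form of the kernel $e^{-\eps\left||g|-|h|\right|}\Gamma(h,g)$ is $\|Ub\|^2$. Hence $U$ extends to a bounded operator on $L^2(G)$, and there is $C_0\geq1$, depending only on $f$, with
\[
2\operatorname{Re}\ip{Z_\eps b}{b}\geq\|Ub\|^2-C_0\|b\|_2^2\qquad\forall b\in L^2(G).
\]

Let $\beta\leq\beta_0=1/C_0$. Then $2\operatorname{Re}\ip{(1+\beta Z_\eps)b}{b}\geq\|b\|_2^2+\beta\|Ub\|^2$, so $1+\beta Z_\eps$ is invertible. We define
\[
b=\beta(1+\beta Z_\eps)^{-1}y_\eps^w .
\]
Assertion (ii) holds by \eqref{eq:Z}. Since $\ip{y^w_\eps}{b}=\ip{w\otimes\zeta_0}{Ub}$, we have
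\[
\|b\|_2^2+\beta\|Ub\|^2\leq2\beta\|w\|\,\|Ub\|\leq\beta\|w\|^2+\beta\|Ub\|^2,
\]
which proves (i).

Next, apply $R_1$ to (ii). We obtain (iii) with $e=Eb$, where
\[
E(h,g)=\big(f(g^{-1}o)-f(g^{-1}ho)\big)Z_\eps(h,g).
\]
The symbol of $E$ is bounded by $|Q(P+P')Q'|\lesssim e^{-\alpha n}$, so $\|E\|\lesssim1$.

Finally, $y_\eps^w-\beta^{-1}b=Z_\eps b$. For $g$ in the support of $a$, the quantity $(ho|o)_{go}\leq|g|$ is bounded, and hence so is $n-k$. For such $g$, the symbol $PQ'+P'Q'$ is bounded by a constant multiple of $e^{-\alpha n}$. Lemma \ref{lem:kernel}(ii) then gives (iv).
\end{proof}

\subsection{The weak type inequality}

\begin{theorem}\label{thm:weak}
There is $t_0>0$, depending only on $f$, such that
\[
k_t(y^w_\eps)\lesssim t^{-1/2}\|w\|\qquad\forall w\in\Hi,\ 0<t\leq t_0,\ 0<\eps\leq1 .
\]
Consequently, for every $\xi\in\A\otimes\Hi$ there are $C_\xi,t_\xi>0$ such that $\kappa_t(\Ca(w,\xi))\leq C_\xi t^{-1/2}\|w\|$ for all $w\in\Hi$ and $0<t\leq t_\xi$.
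\end{theorem}
\begin{proof}
Let $\beta\leq\beta_0$, and let $b_j$ be the function given by Proposition \ref{prop:resolvent} for $w=v_j$. We work in $M_2(M)$ with the trace $\operatorname{Tr}\otimes\tau$. Consider the matrices
\[
Y=(R_ly_\eps^{v_j})_{j,l},\qquad B=(R_lb_j)_{j,l}.
\]
The operator $Y$ is bounded by \eqref{eq:RD}, and $\|B\|_2^2\leq4\beta$. Assertions (ii) and (iii) of the proposition read
\[
Y=\beta^{-1}B+BY+E',\qquad\|E'\|_2\lesssim\sqrt\beta .
\]
Let $q$ be the spectral projection of $|B|$ for $(1/2,\infty)$. Its trace is at most $16\beta$, and $\|B(1-q)\|\leq1/2$. Hence
\[
Y=\big(1-B(1-q)\big)^{-1}\big(\beta^{-1}B+E'+BqY\big).
\]
This writes $Y$ as the sum of an element of $L^2$-norm $\lesssim\beta^{-1/2}$ and an element of rank at most $16\beta$. The same is then true of its entries, so $k_{16\beta}(y_\eps^{v_j})\lesssim\beta^{-1/2}$.

For a general $w$, assertions (i) and (ii) of the proposition and \eqref{eq:kprod} give
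\[
k_{64\beta}(y^w_\eps)\leq\beta^{-1}\|b\|_2+\sum_j(16\beta)^{-1/2}\|b\|_2\,k_{16\beta}(y_\eps^{v_j})\lesssim\beta^{-1/2}\|w\|.
\]
This proves the first assertion. The second follows from Lemma \ref{lem:res}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
We may assume that $f$ is real with $|f|\leq1$. Taking adjoints, we may also replace the symbol $f(go)$ by $f(g^{-1}o)$. Let $x=\lambda(c)$, with $c$ finitely supported and $\tau(|x|)=1$. The polar decomposition gives unit vectors $v,w\in\ell^2(G)$, both bounded as operators, with $c=w*v^*=\ip{w}{\lambda(\cdot)v}$. Choose a realisation of $\lambda$ and let $v'$ be the projection of $\mu(f)v$ onto $\ell^2(G)$. Then
\[
R_1c=y^w+w*(v')^* .
\]
The last term has norm at most $1$ in $L^1(M,\tau)$, so it satisfies the required bound. It also lies in $\ell^2(G)$, and hence so does $y^w$. Letting $\eps\to0$ in Theorem \ref{thm:weak}, we get $k_t(y^w)\lesssim t^{-1/2}$ for $t\leq t_0$. By Chebyshev's inequality, $y^w$ has operator norm $\lesssim1/t$ outside a projection of trace at most $2t$. Since $\tau(1)=1$, this is the weak type bound for $y^w$.
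\end{proof}

\subsection{A uniqueness theorem}

The operators $y_\eps^w$ may tend to zero in measure although $y^w\neq0$. The next result shows that this forces a non-zero residue.

\begin{theorem}\label{thm:unique}
Suppose that $\res(y^{v_0})=\res(y^{v_1})=0$. If $w\in\Hi$ satisfies $\kappa_t(y^w)=0$ for all $t>0$, then $y^w=0$.
\end{theorem}
\begin{proof}
We may assume that $\|w\|\leq1$. Let $a\in C_c(G)$ satisfy $\|a\|_2\leq1$ and $\|\lambda(a)\|\leq1$. Let $0<\delta<1$, $\beta\leq\beta_0$ and $t=\delta\beta$. For each $\eps$, a supremum of three projections gives a projection $p$ with $\tau(p)\leq3t$ and
\[
\|c_\eps(1-p)\|_2\leq k_t(c_\eps)+\eps\qquad\text{for } c=y^w,\ y^{v_0},\ y^{v_1}.
\]
Let $b$ be as in Proposition \ref{prop:resolvent}. Multiplying assertion (ii) on the right by $1-p$, we find
\[
\beta^{-1}b=\beta^{-1}bp+y^w_\eps(1-p)-\sum_j(R_jb)\,y_\eps^{v_j}(1-p).
\]
We multiply on the left by $a^*$ and take the trace. Since $\|b\|_2\leq\sqrt\beta$ and $\|p\|_2\leq\sqrt{3t}$, the Cauchy--Schwarz inequality gives
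\[
|\ip{\beta^{-1}b}{a}|\leq\sqrt{3\delta}+k_t(y^w_\eps)+\eps+\sqrt\beta\sum_j\big(k_t(y_\eps^{v_j})+\eps\big).
\]
Using assertion (iv) and letting $\eps\to0$, we obtain
\[
\Big|\int_Gy^w\,\overline a\Big|\leq C_a\sqrt\beta+\sqrt{3\delta}+\delta^{-1/2}\sum_j\sqrt t\,\kappa_t(y^{v_j}).
\]
As $\beta\to0$ with $\delta$ fixed, the right-hand side tends to $\sqrt{3\delta}$. Since $\delta$ and $a$ are arbitrary and $y^w$ is continuous, $y^w=0$.
\end{proof}

\section{The residue pairing}\label{sec:pairing}

We keep the boundary representation $(\pi,\mu)$ on $\Hi$. Our aim is now to relate its invariant subspaces to the \textbf{residue pairing}
\[
[w,\xi]=\res\big(\Ca(w,\xi)\big),\qquad w\in\Hi,\ \xi\in\A\otimes\Hi .
\]
By Lemma \ref{lem:res}(ii), this pairing is subadditive in each variable up to the factor $\sqrt2$. By Theorem \ref{thm:weak},
\begin{equation}\label{eq:cont}
[w,\xi]\leq C_\xi\|w\| .
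\end{equation}
In particular, $\{w:[w,\xi]=0\}$ is a closed subspace for each $\xi$. Operators on $\Hi$ act on $\A\otimes\Hi$ through the second factor. The following lemma plays the role of Fatou's theorem on Poisson integrals of singular measures.

\begin{lemma}\label{lem:fatou}
Let $u\in\pi(G)'$ and $\xi\in\A\otimes\Hi$, and set $\varphi_w=\Ca(u^*w,\xi)-\Ca(w,u\xi)$. Then $\kappa_t(\varphi_w)=0$ for all $w\in\Hi_s$ and $t>0$, and $\res(\varphi_w)=0$ for all $w\in\Hi$.
\end{lemma}
\begin{proof}
We have $\varphi_w(g)=\ip{w}{\pi(g)(\mu(u\xi)-u\mu(\xi))}$. So $\varphi_w$ is a matrix coefficient, and $\varphi_{\pi(x)w}=x*\varphi_w$ for $x\in C_c(G)$. By Theorem \ref{thm:weak}, there is a constant $C$ with $\kappa_t(\varphi_w)\leq Ct^{-1/2}\|w\|$ for all $w$ and all small $t$. Lemma \ref{lem:res} gives
\[
\kappa_{3t}(\varphi_w)\leq\kappa_t(\varphi_{w-\pi(x)w})+\kappa_{2t}(x*\varphi_w)\leq Ct^{-1/2}\|w-\pi(x)w\|+Ct^{-1}\|x\|_2\|w\| .
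\]
If $w\in\Hi_s$, Lemma \ref{lem:split} makes the right-hand side arbitrarily small. This proves the first assertion. The same lemma shows that $\varphi_w\in L^2(G)$ for a dense set of $w\in\Hi_a$. The set of $w$ with $\res(\varphi_w)=0$ is a closed subspace, so it is all of $\Hi$.
\end{proof}

\begin{proposition}\label{prop:pairing}
Let $w\in\Hi$ and $\xi,\eta\in\A\otimes\Hi$.
\begin{enumerate}
\item $[yw,\xi]\leq\|y\|\,[w,\xi]$ for all $y\in\pi(G)''$.
\item $[u^*w,\xi]=[w,u\xi]$ for all $u\in\pi(G)'$.
\item (\textbf{Reciprocity}) If $\xi$ and $\eta$ take their values in two orthogonal invariant subspaces, then $[\mu(\eta),\xi]=[\mu(\xi),\eta]$.
\item If $w\in\Hi_a$, then $[w,\xi]=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) For $x\in C_c(G)$, the value of $\Ca(\pi(x)w,\xi)-x*\Ca(w,\xi)$ at $g$ is
\[
\int x(h)\,\big\langle\pi(h)w,\pi(g)\big(\xi(g^{-1}o)-\xi(g^{-1}ho)\big)\big\rangle\,dh .
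\]
We have $(g^{-1}o|g^{-1}ho)_o\geq|g|-|h|$. So the H\"older condition and \eqref{eq:RD} show that this function is in $L^2(G)$. Lemma \ref{lem:res} then gives $[\pi(x)w,\xi]\leq\|\lambda(x)\|[w,\xi]$.

Since $\pi$ is tempered, Kaplansky's density theorem provides $x_m\in C_c(G)$ with $\|\lambda(x_m)\|\leq\|y\|$ and $\pi(x_m)w\to yw$. For $0<\theta<1$, Lemma \ref{lem:res}(i) and \eqref{eq:cont} give
\[
[yw,\xi]\leq(1-\theta)^{-1/2}\|y\|[w,\xi]+\theta^{-1/2}C_\xi\|yw-\pi(x_m)w\|.
\]
We let $m\to\infty$ and then $\theta\to0$.

(ii) This follows from Lemmas \ref{lem:fatou} and \ref{lem:res}(ii).

(iii) Consider the function
\[
L(g)=\big\langle\eta(go)-\mu(\eta),\ \pi(g)\big(\xi(g^{-1}o)-\mu(\xi)\big)\big\rangle .
\]
We claim that $L\in L^2(G)$ for all $\xi$ and $\eta$. By linearity, assume that $\xi=f\otimes v$ and $\eta=f'\otimes v'$, where $f$ and $f'$ are real with a common H\"older exponent $\alpha$. Then $L(g)=\ip{\mu(\Psi(g,\cdot))v'}{\pi(g)v}$ with
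\[
\Psi(g,\omega)=\big(f'(go)-f'(\omega)\big)\big(f(g^{-1}o)-f(g^{-1}\omega)\big).
\]
By \eqref{eq:gromov} we have $|\Psi(g,\omega)|\lesssim e^{-\alpha(go|\omega)_o-\alpha(o|\omega)_{go}}\lesssim e^{-\alpha|g|}$. The claim follows from Lemma \ref{lem:kernel}(i).

Now let $p\in\pi(G)'$ be a projection with $p\eta=\eta$ and $p\xi=0$. Splitting the inner product that defines $L$ along $p$ and $1-p$, we get
\[
L=-\Ca\big(p\mu(\xi),\eta\big)^*-\Ca\big((1-p)\mu(\eta),\xi\big).
\]
Hence $[p\mu(\xi),\eta]=[(1-p)\mu(\eta),\xi]$. By (ii), the projections can be removed from both sides.

(iv) By Lemma \ref{lem:split}, $\Ca(w,\xi)\in L^2(G)$ for a dense set of $w\in\Hi_a$.
\end{proof}

\begin{proposition}\label{prop:vanish}
Let $\Ki\subseteq\Hi$ be an invariant subspace that is cyclic for $\mu$. Suppose that $[w,\xi]=0$ for all $w\in\Ki$ and $\xi\in\A\otimes\Ki$. Then every invariant subspace of $\Hi_s$ is invariant under $\mu$.
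\end{proposition}
\begin{proof}
We first show that the pairing vanishes identically. By Proposition \ref{prop:pairing}(ii), $[w,\xi]=0$ for all $w\in\Hi$ and $\xi\in\A\otimes\Ki$. For $\eta\in\A\otimes\Ki^\perp$, reciprocity gives $[\mu(\xi),\eta]=[\mu(\eta),\xi]=0$. The vectors $\mu(\xi)$ with $\xi\in\A\otimes\Ki$ are dense in $\Hi$, so $[w,\eta]=0$ for all $w$, as desired.

Now let $p$ be the projection onto an invariant subspace of $\Hi_s$. Let $w\in p\Hi$, let $v$ be a unit vector with $pv=0$, and let $f\in\A$ be real with $|f|\leq1$. Lemma \ref{lem:fatou} with $u=p$ shows that $\kappa_t(\Ca(w,f\otimes v))=0$ for all $t$. By Theorem \ref{thm:unique}, $\Ca(w,f\otimes v)=0$. The value of this function at $1_G$ is $-\ip{w}{\mu(f)v}$. Hence $\mu(f)w\in p\Hi$.
\end{proof}

\begin{corollary}\label{cor:lebesgue}
The subspaces $\Hi_a$ and $\Hi_s$ are invariant under $\mu$.
\end{corollary}
\begin{proof}
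Let $\Hi'$ be the boundary subrepresentation generated by $\Hi_a$. By Proposition \ref{prop:pairing}(iv), Proposition \ref{prop:vanish} applies to $\Hi_a\subseteq\Hi'$. So $\Hi'\cap\Hi_s$ is invariant under $\mu$. Hence so is its orthogonal complement $\Hi_a$ in $\Hi'$, and so is $\Hi_s=\Hi_a^\perp$.
\end{proof}

\section{Proof of Theorems \ref{thmA} and \ref{thmB}}\label{sec:proofs}

Both proofs follow the same plan. By reciprocity, the residue pairing on an invariant subspace is controlled by any invariant subspace to which $\mu$ connects it. Two independent such subspaces force the pairing to vanish, and this contradicts Proposition \ref{prop:vanish}.

\subsection{Realisations of an irreducible representation}

\begin{proposition}\label{prop:length}
Let $(\pi,\mu)$ be a boundary representation on $\Hi$. Let $\Hi_1\subseteq\Hi$ be an irreducible singular invariant subspace that is cyclic for $\mu$. Then $\Hi_1^\perp$ is zero or irreducible.
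\end{proposition}
\begin{proof}
Suppose for a contradiction that $\Hi_1^\perp=\Hi_2\oplus\Hi_3$ with $\Hi_2$ and $\Hi_3$ non-zero and invariant. Let $p_j$ be the projection onto $\Hi_j$, and fix $w\in\Hi_1$.

Let $j\in\{2,3\}$. Since $\mu(\A\otimes\Hi_1)$ is dense, it is not orthogonal to $\Hi_j$. So there is $\eta_j\in\A\otimes\Hi_j$ with $p_1\mu(\eta_j)\neq0$. As $\Hi_1$ is irreducible, there is $y_j\in\pi(G)''$ with $y_jp_1\mu(\eta_j)=w$. For every $\xi\in\A\otimes\Hi_1$, Proposition \ref{prop:pairing} and \eqref{eq:cont} give
\begin{equation}\label{eq:dominate}
[w,\xi]\leq\|y_j\|\,[p_1\mu(\eta_j),\xi]=\|y_j\|\,[p_j\mu(\xi),\eta_j]\leq\|y_j\|\,C_{\eta_j}\|p_j\mu(\xi)\| .
\end{equation}

Given $\xi\in\A\otimes\Hi_1$, choose $\xi_m\in\A\otimes\Hi_1$ with $\mu(\xi_m)\to p_3\mu(\xi)$. By \eqref{eq:dominate} with $j=2$, we have $[w,\xi_m]\to0$. By \eqref{eq:dominate} with $j=3$, we have $[w,\xi-\xi_m]\to0$. Hence $[w,\xi]=0$. Proposition \ref{prop:vanish} now shows that $\Hi_1$ is invariant under $\mu$. So $\Hi_1=\Hi$, a contradiction.
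\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\pi$ be irreducible and singular. We call a realisation irreducible if its boundary representation is. The \textbf{length} of a realisation is the number of irreducible summands of $\pi'$. By Proposition \ref{prop:length}, every realisation has length at most two.

A realisation that is not irreducible is thus the sum of two boundary representations that are irreducible under $G$. By cyclicity and Schur's lemma, the two components of $\iota$ are non-zero multiples of unitaries. They define two perfect realisations, which are distinct because the image of $\iota$ is cyclic. So the realisation has the form described in the definition of duplicity. In particular, $\pi$ has at least one irreducible realisation, and it remains to count these.

We claim that $\pi$ occurs at most once in an irreducible boundary representation $\Hi$. Suppose that $\iota_1$ and $\iota_2$ are non-proportional isometric intertwiners into $\Hi$. The proper non-zero boundary subrepresentations of $\Hi\oplus\Hi=\Hi\otimes\mathbb C^2$ are of the form $\Hi\otimes\ell$ with $\ell$ a line. None of them contains the image of $(\iota_1,\iota_2)/\sqrt2$. This map is therefore a realisation of length at least four, which is impossible.

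It follows that distinct irreducible realisations have inequivalent boundary representations. Hence, for any finite family of them, the normalised diagonal map into their direct sum is again a realisation. The sum of their lengths is therefore at most two. This leaves three cases: a single irreducible realisation of length one, two of length one, or a single one of length two. In the last case the two summands are inequivalent by the claim. These cases are monotony, duplicity and oddity.
\end{proof}

\subsection{Irreducible boundary representations}

In Theorem \ref{thmB} we do not know in advance that $\pi$ has an irreducible subrepresentation. The following consequence of modular theory replaces the operators $y_j$ used above.

\begin{lemma}\label{lem:ore}
Let $N$ be a von Neumann algebra on a separable Hilbert space $\Ki$. Let $\mathcal D$ and $\mathcal D'$ be dense linear subspaces, each stable under both $N$ and $N'$. Then $\mathcal D\cap\mathcal D'$ is dense.
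\end{lemma}
\begin{proof}
The closure of $\mathcal D\cap\mathcal D'$ is $z\Ki$ for a central projection $z\in N$. Suppose that $z\neq1$. Choose $v\in(1-z)\mathcal D$ and $w\in\mathcal D'$ with $\ip vw\neq0$. Let $\varphi$ and $\psi$ be the vector functionals of $v$ and $w$ on $N$, and let $p$ and $q$ be their supports. Then $qp\neq0$.

Choose normal positive functionals $\varphi'$ and $\psi'$ with supports $1-p$ and $1-q$. The functional $\theta(a)=(\varphi+\varphi')(a_{11})+(\psi+\psi')(a_{22})$ on $M_2(N)$ is faithful, and its modular group fixes $p\otimes e_{11}$ and $q\otimes e_{22}$. The entire analytic elements for this group are weakly dense. Each such element $a$ satisfies $\theta(a^*\cdot a)\leq C\theta$ for some constant $C$ \cite[Chapter VIII]{Tak03}. Hence there is a non-zero $x\in qNp$ such that $x\otimes e_{21}$ is analytic. Evaluating the inequality at $qy^*yq\otimes e_{22}$ gives
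\[
\|yxv\|^2\leq C\|yw\|^2\qquad\forall y\in N .
\]
So the map $yw\mapsto yxv$ extends to an element $u\in N'$, and $xv=uw$ belongs to $\mathcal D\cap\mathcal D'\cap(1-z)\Ki$. This vector is not zero, since $x=xp\neq0$. This contradicts the definition of $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $(\pi,\mu)$ be an irreducible boundary representation on $\Hi$. By Corollary \ref{cor:lebesgue}, either $\Hi=\Hi_a$, which is case (i), or $\Hi=\Hi_s$. Assume the latter. It suffices to show that $\Hi$ is not an orthogonal sum of three non-zero invariant subspaces. Indeed, $\pi$ is then irreducible or a sum of two irreducible representations. In the second case $\Hi$ is an imperfect irreducible realisation of each summand, so the summands are inequivalent by Theorem \ref{thmA}.

Suppose for a contradiction that $\Hi=\Hi_1\oplus\Hi_2\oplus\Hi_3$ is such a decomposition, with projections $p_1,p_2,p_3$. Let $N$ be the restriction of $\pi(G)''$ to $\Hi_1$, and fix $f\in\A$. For a finite sum $B=\sum f_l\otimes\pi(g_l)$ with $f_l\in\A$ and $g_l\in G$, we write
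\[
\mu(B)=\sum\mu(f_l)\pi(g_l),\qquad Bv=\sum f_l\otimes\pi(g_l)v\in\A\otimes\Hi,
\]
so that $\mu(Bv)=\mu(B)v$. The operators $\mu(B)$ form a $*$-algebra acting irreducibly on $\Hi$. By Kaplansky's density theorem and separability, there is a sequence $(B_m)$ such that $\mu(B_m)\to p_3\mu(f)$ strongly. Set
\begin{align*}
\mathcal D_2&=\{w\in\Hi_1:[w,B_mv]\to0\quad\forall v\in\Hi_1\},\\
\mathcal D_3&=\{w\in\Hi_1:[w,f\otimes v-B_mv]\to0\quad\forall v\in\Hi_1\}.
\end{align*}
These are linear subspaces. They are stable under $N$ by Proposition \ref{prop:pairing}(i). They are stable under $N'$ by Proposition \ref{prop:pairing}(ii), because $u(B_mv)=B_m(uv)$ for $u\in N'$.

For $\eta\in\A\otimes\Hi_2$ and $v\in\Hi_1$, reciprocity gives
\[
[p_1\mu(\eta),B_mv]=[p_2\mu(B_m)v,\eta]\leq C_\eta\|p_2\mu(B_m)v\|\longrightarrow0 .
\]
Thus $\mathcal D_2$ contains $p_1\mu(\A\otimes\Hi_2)$. In the same way $\mathcal D_3$ contains $p_1\mu(\A\otimes\Hi_3)$, since $p_3(\mu(f)-\mu(B_m))v\to0$. As $(\pi,\mu)$ is irreducible, both subspaces are dense in $\Hi_1$. By Lemma \ref{lem:ore}, so is $\mathcal D_2\cap\mathcal D_3$.

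Every $w$ in this intersection satisfies $[w,f\otimes v]=0$ for all $v\in\Hi_1$. By \eqref{eq:cont}, the same holds for every $w\in\Hi_1$. Since $f$ was arbitrary, Proposition \ref{prop:vanish} applies with $\Ki=\Hi_1$ and shows that $\Hi_1$ is invariant under $\mu$. This contradicts the irreducibility of $(\pi,\mu)$.
\end{proof}

\end{document}
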